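# Critical well-posedness of the compressible Navier–Stokes equations with arbitrary bounded density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the barotropic Navier–Stokes equations with constant viscosities in $\mathbb R^n$, $n\ge2$, for any locally Lipschitz pressure law. The initial density is any measurable function bounded above and away from zero. The initial momentum $m_0$ lies in a space containing the critical Besov space $\dot B^{n/p-1}_{p,2}$, for any finite $p$. We prove that a local solution exists if and only if $(1-\Delta)^{-1}\operatorname{div}m_0$ is bounded, and that it is unique. We also show that the summation index $2$ cannot be increased.

## 1. Introduction

Consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-Lu+\nabla P(\rho)=0,\qquad(\rho,\rho u)|_{t=0}=(\rho_0,m_0).\tag{1.1}$$
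Here $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, with constants $\mu>0$ and $\nu:=2\mu+\lambda>0$. The pressure $P$ is locally Lipschitz on $(0,\infty)$ and need not be monotone.

### Known results

*Critical spaces.* Danchin [D] proved local existence and uniqueness for
$$\rho_0-1\in\dot B^{n/p}_{p,1},\qquad\inf\rho_0>0,\qquad u_0\in\dot B^{n/p-1}_{p,1},\qquad1<p<2n.$$
He raised two questions: whether discontinuous densities can be treated at critical regularity, and whether a modified velocity allows one to go beyond $p=2n$. Haspot [Ha1] allowed different Lebesgue exponents for $\rho_0$ and $u_0$. Guo, Yang and Zhang [GYZ] proved continuity of the Eulerian solution map for $1\le p<2n$. In these results the density is continuous and the summation index is $1$. In Danchin's spaces the problem is ill-posed for $p>2n$ ([CMZ], for $n=3$) and for $p=2n$ [IO].

*Discontinuous densities.* Solutions with bounded density were constructed, for subcritical velocities, in [Ho1, De, DFP, DM]. Uniqueness was obtained for linear pressure laws [Ho2, DM], and for general pressure laws under striated regularity of the density [DFP]; see [FM] for the heat-conducting case. Recently, Pescatore and Violini [PV] proved uniqueness on $\mathbb T^2$ for general $C^1$ pressure laws and bounded density, vacuum included. They assume $\operatorname{div}u\in L^1_tL^\infty_x$ for both solutions and that one of them has the $H^1$ regularity of [DM]. Rough densities with critical velocities were treated for the pressureless system by Xu [Xu].

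### Results

A **solution on $[0,T]$** is a pair $(\rho,u)$ with
$$\log\rho\in L^\infty((0,T)\times\mathbb R^n),\qquad u\in L^2(0,T;L^\infty),$$
that satisfies (1.1), with its initial data, against test functions in $C_c^\infty([0,T)\times\mathbb R^n)$. We assume no bound on derivatives, no energy inequality and no decay at infinity.

Fix $n<p<\infty$ and put $\sigma=n/(2p)\in(0,\frac12)$. Let $\|f\|_{q,ul}=\sup_x\|f\|_{L^q(B(x,1))}$. For a tempered distribution $m_0$, set $h(t)=e^{t\Delta}m_0$ and
$$\|m_0\|_{\mathcal B_p}^2=\int_0^1t^{-2\sigma}\|h\|_{p,ul}^2\,dt,\qquad\mathcal E(T)=\sqrt T+\Big(\int_0^Tt^{-2\sigma}\|h\|^2_{p,ul}\,dt\Big)^{1/2}.$$
Thus $\mathcal B_p$ is the uniformly local version of $B^{n/p-1}_{p,2}$. It contains $L^\infty$, the Lorentz space $L^{n,2}$, and $\dot B^{n/q-1}_{q,2}$ for $1\le q\le p$. For $m_0\in\mathcal B_p$ we have $\mathcal E(T)\to0$ as $T\to0$.

**Theorem 1.** *Let $n\ge2$, $n<p<\infty$, $\log\rho_0\in L^\infty$ and $m_0\in\mathcal B_p$. Put $\Psi_0=(1-\Delta)^{-1}\operatorname{div}m_0$.*

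1. *A solution exists on some interval $[0,T]$ if and only if $\Psi_0\in L^\infty$. More precisely, for each $A$ there are $\varepsilon_A,C_A>0$ with the following property. If*
$$\|\log\rho_0\|_\infty+\|\Psi_0\|_\infty+\|m_0\|_{\mathcal B_p}\le A\tag{1.2}$$
*and $\mathcal E(T)\le\varepsilon_A$, there is a solution on $[0,T]$ with $|\log\rho|\le C_A$ and*
$$\|u\|_{L^2L^\infty}+\sup_{0<t\le T}\big(t^{1/2}\|u\|_\infty+t\|\operatorname{div}u\|_\infty+t^{3/2}\|\partial_tu+u\cdot\nabla u\|_\infty\big)\le C_A\mathcal E(T).$$
2. *On any interval $[0,T]$ there is at most one solution.*
3. *Suppose $(\rho_0^j,m_0^j)\to(\rho_0,m_0)$ in $L^1_{loc}\times\mathcal B_p$, and (1.2) holds uniformly in $j$. Then, on a common interval $[0,T]$, $\rho^j\to\rho$ in $L^1_{loc}$ and $u^j\to u$ locally uniformly in $(0,T]\times\mathbb R^n$.*

**Theorem 2.** *There are divergence-free Schwartz fields $u_0^j$ and times $T_j\to0$ with the following properties. First, $u_0^j\to0$ in $\dot B^{n/q-1}_{q,s}$ for all $1\le q\le\infty$ and $s>2$, and also in $L^n$ if $n\ge3$. Second, the solution with data $(1,u_0^j)$ exists on $[0,T_j]$, and $\|\log\rho^j\|_{L^\infty((0,T_j)\times\mathbb R^n)}\to\infty$.*

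### What is new

The condition $\Psi_0\in L^\infty$ is automatic when $m_0\in\dot B^{n/p-1}_{p,1}+L^\infty$, and $L^{n,1}\subset\dot B^{n/p-1}_{p,1}$. So for **every** $\rho_0$ bounded above and away from zero, Theorem 1 gives existence and uniqueness in each of the following cases.

* $m_0\in\dot B^{n/q-1}_{q,1}$ for any $1\le q<\infty$. By the product law this includes Danchin's data. His solutions lie in our class, so they coincide with ours.
* $u_0\in L^{n,1}+L^\infty$. This includes $\dot B^{n/q-1}_{q,1}$ for $q<n$, and $H^1$ for $n=2,3$.
* $u_0\in\dot H^{n/2-1}$ (that is, $L^2$ if $n=2$) and $\Psi_0\in L^\infty$.

For constant viscosities, this admits discontinuous densities at critical regularity, and it removes the restriction $p<2n$ once the momentum is taken as the datum. To my knowledge, uniqueness for general bounded densities and nonlinear pressure is new for $n\ge3$ even when $u_0$ is smooth. There is no conflict with [CMZ, IO], since we prescribe $m_0$ and claim no Besov bound for $u(t)$.

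Unlike [D], we do not treat density-dependent viscosities, and we prove continuous rather than Lipschitz dependence. Unlike [PV], we exclude vacuum.

### Tools and conventions

We use the following known ideas:

* the effective flux and the equation for the acceleration [Ho1], and the effective velocity [Ha1, DFP];
* the commutator identity for $\Delta^{-1}\operatorname{div}(\rho u)$ and the defect argument for $\rho\log\rho$ [L, De];
* local space-time norms in the spirit of [KT, Xi], and the compactness method for regularity [AL];
* Lagrangian comparison by duality [Ho2], maximal functions along flows [CD], and the splitting of a pressure difference into compression and displacement [PV].

The momentum was used as the main variable, in other settings, in [Ha2, GSY].

We use these results of DiPerna and Lions [DL]. Let $v\in L^1(0,T;L^\infty\cap W^{1,1}_{loc})$, $\log\rho\in L^\infty$, and $\partial_t\rho+\operatorname{div}(\rho v)=0$. Then $\rho\in C([0,T];L^1_{loc})$, and for $b\in C^1$,
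$$\partial_tb(\rho)+\operatorname{div}(b(\rho)v)=(b(\rho)-\rho b'(\rho))\operatorname{div}v.\tag{1.3}$$
On time intervals where $\operatorname{div}v$ is bounded, the flow of $v$ transports $\rho\,dx$, and $\frac d{dt}\log\rho=-\operatorname{div}v$ along almost every trajectory.

Throughout, $\gamma=\sigma/2$, and $L^2_\pm$ has the norm $\|g\|_\pm^2=\int|g|^2e^{\pm\langle x\rangle}dx$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. Unless stated otherwise, constants depend only on $n,p,\mu,\lambda,P$ and the density bound $K$ below.

## 2. The linear momentum equation

Call $(\rho,v)$ *admissible* on a time interval $I$ if, on $I\times\mathbb R^n$,
$$K^{-1}\le\rho\le K,\qquad v\in L^2(I;L^\infty),\qquad\partial_t\rho+\operatorname{div}(\rho v)=0.$$
Define
$$\mathcal Hw=\partial_t(\rho w)+\partial_j(\rho v^jw)-Lw,\qquad\mathcal H^*\phi=-\rho(\partial_t+v\cdot\nabla)\phi-L\phi .$$
If $w\in H^1_{loc}$ in space-time, then $\mathcal Hw=\rho\dot w-Lw$, where $\dot w=\partial_tw+v\cdot\nabla w$. Put
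$$[v]_T=\sup_{0<t\le T}\|v\|_{L^2(t/2,t;L^\infty)}.$$
Admissibility and these norms are preserved by the scaling $\rho(r^2t,rx)$, $rv(r^2t,rx)$. Let
$$\mathcal W=\{\phi\in H^1(0,T;L^2)\cap L^2(0,T;H^2):\phi(T)=0\},\qquad\mathcal W_+=e^{-\langle x\rangle/2}\mathcal W.$$
We have $\mathcal W\subset C([0,T];H^1)$, and $C_c^\infty([0,T)\times\mathbb R^n)$ is dense in both spaces.

**Lemma 2.1.** *Let $(\rho,v)$ be admissible on $(0,T)$, with $T\le1$.*

*(a) $\mathcal H^*$ is an isomorphism $\mathcal W\to L^2L^2$ and $\mathcal W_+\to L^2L^2_+$. The inverses are bounded in terms of $K$ and $\|v\|_{L^2L^\infty}$.*

*(b) If $\phi\in\mathcal W$ and $\mathcal H^*\phi=g_0+\operatorname{div}g$, then $\|\phi\|_{L^\infty L^2}+\|\nabla\phi\|_{L^2L^2}\le C(\|g_0\|_{L^1L^2}+\|g\|_{L^2L^2})$.*

*(c) If $[v]_T$ is small enough, depending on $K$, then for all $\phi\in\mathcal W_+$,*
$$\int_0^Tt^{2\gamma}\big(\|\partial_t\phi\|_+^2+\|\nabla^2\phi\|_+^2+t^{-1}\|\nabla\phi\|_+^2\big)dt\le C\int_0^Tt^{2\gamma}\|\mathcal H^*\phi\|_+^2\,dt.$$

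*Proof.* Whether or not we conjugate by $e^{\langle x\rangle/2}$, the equation has the form
$$-\rho\partial_t\varphi-L\varphi=f+B\varphi,\qquad|B\varphi|\le C(1+|v|)(|\varphi|+|\nabla\varphi|),\qquad\varphi\in\mathcal W.$$
Let $E=\|\varphi\|_2^2-\langle L\varphi,\varphi\rangle\simeq\|\varphi\|^2_{H^1}$. Multiply by $-\partial_t\varphi$, and use the equation with $\|\nabla^2\varphi\|_2\le C\|L\varphi\|_2$. This gives
$$-E'+C^{-1}\big(\|\partial_t\varphi\|_2^2+\|\nabla^2\varphi\|_2^2\big)\le C\|f\|_2^2+C(1+\|v\|_\infty^2)E.\tag{2.1}$$
Only the bounds on $\rho$ and $B$ were used. Gronwall's lemma and the method of continuity, starting from $\rho=1$ and $B=0$, give (a).

For (b), multiply by $\phi$ and use $\frac d{dt}\int\rho|\phi|^2=2\int\rho\,\phi\cdot\dot\phi$.

For (c), note that $\int_s^t\|v\|_\infty^2\le[v]_T^2(1+\log_2(t/s))$. For small $[v]_T$, (2.1) therefore gives
$$E(s)\le C\int_s^T(t/s)^\gamma\|f(t)\|_2^2\,dt.$$
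Dyadic summation gives $\int_0^ts^\gamma(s^{-1}+\|v\|_\infty^2)\,ds\le Ct^\gamma$. Hence
$$\int_0^Ts^{2\gamma}(s^{-1}+\|v\|_\infty^2)E\,ds\le C\int_0^Tt^{2\gamma}\|f\|_2^2\,dt.$$
To finish, multiply (2.1) by $t^{2\gamma}$ and integrate, noting that $-\int_0^Tt^{2\gamma}E'\,dt\ge0$. ∎

Write $Q_r(t,x)=(t-r^2,t)\times B(x,r)$ and $Q_r=Q_r(0,0)$. In the next two lemmas, $(\rho,v)$ is admissible on $(-1,0)$, and $w,f,G\in L^2(Q_1)$ satisfy
$$\mathcal Hw=f+\operatorname{div}G\quad\text{in }\mathcal D'(Q_1).$$

**Lemma 2.2.** *If $\|v\|_{L^2L^\infty}\le1$ and $r<1$, then*
$$\|w\|_{L^\infty_tL^2_x(Q_r)}+\|\nabla w\|_{L^2(Q_r)}\le C_r\|(w,f,G)\|_{L^2(Q_1)}.$$
*If $G=0$, the same bound holds for $\partial_tw$ and $\nabla^2w$ in $L^2(Q_r)$.*

*Proof.* Let $\zeta$ be a cutoff vanishing near the parabolic boundary of $Q_1$. Then
$$\mathcal H(\zeta w)=\zeta\mathcal Hw+\rho\dot\zeta w-[L,\zeta]w=f'+\operatorname{div}G',$$
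with $\|f'\|_{L^1L^2}+\|G'\|_2\le C\|(w,f,G)\|_2$. Test this with $(\mathcal H^*)^{-1}(g_0+\operatorname{div}g)$ for smooth compactly supported $g_0,g$. Lemma 2.1(b) and duality give the first claim.

If $G=0$, the first claim shows that $\mathcal H(\zeta w)\in L^2L^2$. By Lemma 2.1(a) with time reversed, there is $\tilde w\in H^1L^2\cap L^2H^2$ with zero initial value and $\mathcal H\tilde w=\mathcal H(\zeta w)$. The difference $\zeta w-\tilde w$ annihilates the range of $\mathcal H^*$, so it vanishes. ∎

On cylinders, $C^{1/2}$ refers to the distance $|x|+|t|^{1/2}$. Define a Morrey norm by
$$\|g\|^2_{\mathcal M(Q)}=\sup_{Q_r(t,x)\subset Q}\ \frac r{|Q_r|}\int_{Q_r(t,x)}|g|^2 .$$
By Hölder's inequality, $\|g\|_{\mathcal M(Q)}\le C\|g\|_{L^{2n+4}(Q)}$.

**Lemma 2.3.** *There is $\delta=\delta(K)>0$ with the following property. Suppose $\|v\|_{L^2L^\infty}\le\delta$, and let $N=\|w\|_{L^2(Q_1)}+\|(f,G)\|_{\mathcal M(Q_1)}$.*

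*(a) $\|w\|_{C^{1/2}(Q_{1/2})}+\|\nabla w\|_{\mathcal M(Q_{1/2})}\le CN$.*

*(b) If also $G=0$ and $|v|\le1$, then $\|\nabla w\|_{C^{1/2}(Q_{1/2})}\le CN$.*

*Proof.* For $d=0,1$, let $E_d(r)$ be the minimum of $(|Q_r|^{-1}\int_{Q_r}|w-\pi|^2)^{1/2}$ over polynomials $\pi(x)$ of degree at most $d$.

*Step 1: $v=f=G=0$.* Then $\rho$ is independent of $t$, so $\partial_tw$ solves the same equation. Iterating Lemma 2.2 bounds every $\partial_t^jw$ in $L^\infty_tL^2_x$ on smaller cylinders. Apply interior elliptic estimates and Sobolev embedding finitely many times to $L\partial_t^jw=\rho\,\partial_t^{j+1}w$. This bounds $\partial_t^jw$ in $L^\infty_tW^{2,q}_x(Q_{1/2})$ for every finite $q$. In particular,
$$E_d(\theta)\le C\theta^{d+3/4}\|w\|_{L^2(Q_1)}.$$

*Step 2: small $v$.* Fix $\theta<1/2$ and let $f=G=0$. If $\delta$ is small, depending on $\theta$, the same bound holds with $2C$ in place of $C$. Otherwise there are counterexamples with $\|w_j\|_{L^2(Q_1)}=1$ and $v_j\to0$ in $L^2L^\infty$. By Lemma 2.2, a subsequence of $w_j$ converges strongly in $L^2(Q_r)$ for every $r<1$. The densities converge weak-$*$ to a function independent of $t$. The limit solves the equation of Step 1 and contradicts its bound.

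For general $f,G$, Lemma 2.1(a) shows that $\mathcal H^*\phi\mapsto\int_{Q_1}(f\cdot\phi-G:\nabla\phi)$ is a bounded functional on $L^2$. It is represented by a particular solution of norm at most $C\|(f,G)\|_2$, which we subtract from $w$. Fixing $\theta$ small and then $\delta$, we obtain
$$E_d(\theta)\le\tfrac12\theta^{d+1/2}|Q_1|^{-1/2}\|w\|_{L^2(Q_1)}+C\|(f,G)\|_{L^2(Q_1)}.\tag{2.2}$$

*Step 3: iteration.* Centre the cylinders at any point of $\overline{Q_{1/2}}$, and let $r\le1/2$. Apply (2.2), rescaled, to $w-\pi_r$, where $\pi_r$ is the minimizer.

For $d=0$ we have $\mathcal H\pi_r=0$. So $E_0(\theta r)\le\frac12\theta^{1/2}E_0(r)+CNr^{1/2}$, and therefore $E_0(r)\le CNr^{1/2}$. Campanato's characterization of Hölder spaces, and Lemma 2.2 applied to $w-\pi_r$, give (a).

For $d=1$ we have $\mathcal H\pi_r=\rho v\cdot\nabla\pi_r$ and $|\nabla\pi_r|\le CE_0(r)/r\le CNr^{-1/2}$. Under the hypotheses of (b), this gives $E_1(\theta r)\le\frac12\theta^{3/2}E_1(r)+CNr^{3/2}$. Hence $E_1(r)\le CNr^{3/2}$, and Campanato's characterization gives (b). ∎

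## 3. Estimates for the velocity

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$$k(x)=\chi(|x|)\frac{x}{|S^{n-1}||x|^n}.$$
Then $k=\nabla\Phi$ with $\Phi\in W^{1,1}$ compactly supported. Also $\operatorname{div}k=\delta_0-\eta$, where $\eta$ is a smooth, nonnegative, radial mollifier. Put $\eta_r=r^{-n}\eta(\cdot/r)$ and $\eta_0=\delta_0$. For bounded $f$, standard singular integral estimates for $z=k*f$ give, for every finite $q$,
$$\|z\|_\infty+\|\nabla z\|_{q,ul}\le C_q\|f\|_\infty,\qquad|z(x)-z(x')|\le C\|f\|_\infty|x-x'|\Big(1+\log_+\frac1{|x-x'|}\Big).\tag{3.1}$$

For $m_0\in\mathcal B_p$ define
$$c(t)=\sqrt t+\Big(\int_0^t(s/t)^\sigma s^{-2\sigma}\|h(s)\|_{p,ul}^2\,ds\Big)^{1/2},\qquad c_T=\sup_{0<t\le T}c(t).$$
Then $c_T\le\mathcal E(T)$, and Fubini's theorem gives $\int_0^Tc(t)^2\,dt/t\le C\mathcal E(T)^2$.

A field $u\in L^2L^2_-$ solves $\mathcal Hu+\nabla P(\rho)=0$ with initial momentum $m_0$ exactly when
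$$\iint u\cdot\mathcal H^*\phi=\iint\big(P(\rho)\operatorname{div}\phi-h\cdot(\partial_t\phi+\Delta\phi)\big)\qquad\text{for all }\phi\in\mathcal W_+.\tag{3.2}$$

**Proposition 3.1.** *There is $\varepsilon_0=\varepsilon_0(K)\in(0,1)$ with the following property. Let $(\rho,v)$ be admissible on $(0,T)$, with $[v]_T\le\varepsilon_0$ and $c_T\le\varepsilon_0$. Let $u\in L^2L^2_-$ satisfy (3.2).*

*(a) For $0<t\le T$,*
$$t^{1/2}\|u\|_\infty+t^{3/4}\|u\|_{\dot C^{1/2}}+t^{1/2-\sigma}\|u\|_{p,ul}\le C_1c(t).\tag{3.3}$$

*(b) Suppose also that $v=\eta_\ell*u$ for some $\ell\in[0,1]$. Let $F=\nu\operatorname{div}u-P(\rho)$. Then $u\in H^1_{loc}$ in space-time for $t>0$, and*
$$t\|F\|_\infty+t^{5/4}\|F\|_{\dot C^{1/2}}+t^{1-\sigma}\|\nabla u\|_{p,ul}+t^{3/2}\|\dot u\|_\infty\le Cc(t),\tag{3.4}$$
$$|u(t,x)-u(t,x')|\le C\Big(\frac{c(t)}t+\log\frac1r\Big)|x-x'|+Cr\qquad(0<r<1).\tag{3.5}$$
*For each $\tau>0$, $u$ and $F$ are Hölder continuous on $[\tau,T]\times\mathbb R^n$. All bounds are independent of $\ell$.*

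*Proof.* Fix $(t_0,x_0)$. Rescale so that $u$ becomes $\sqrt{t_0}\,u(t_0t,x_0+\sqrt{t_0}x)$, and likewise $v$ and $h$. The time interval becomes $(0,1)$ and the pressure law becomes $t_0P$. We keep the same letters, so now $|P|\le Ct_0$. Put $Z_j=Q_{2^{-j}}(1,0)$.

*Step 1: a local $L^2$ bound.* By (3.2), Lemma 2.1(c) and duality,
$$\|t^{-\gamma}u\|_{L^2L^2_-}\le C\alpha,\qquad\alpha=\alpha(t_0,x_0):=t_0+\|t^{-\gamma}h\|_{L^2L^2_-}.$$
In the original variables,
$$(\alpha-t_0)^2=\int_0^{t_0}(t_0/s)^\sigma\int|h(s,y)|^2\,t_0^{-n/2}e^{-\langle(y-x_0)/\sqrt{t_0}\rangle}\,dy\,ds.$$
Hölder's inequality, and Young's inequality in the uniformly local $L^{p/2}$ norm, give respectively
$$\bar\alpha:=\sup_{x_0}\alpha(t_0,x_0)\le Cc(t_0),\qquad\|\alpha(t_0,\cdot)\|_{p,ul}\le Ct_0^\sigma c(t_0).\tag{3.6}$$
Lemma 2.3(a) on $Z_1$, with $G=-P\,\mathrm{Id}$, gives
$$\|u\|_{C^{1/2}(Z_2)}+\|\nabla u\|_{\mathcal M(Z_2)}\le C\alpha.$$
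Together with (3.6), this proves (a).

Since $x_0$ is arbitrary, every bound on $Z_j$ also holds on its spatial translates, with $\bar\alpha$ in place of $\alpha$. In case (b), these bounds pass from $u$ to $v$ by convolution. We take $\varepsilon_0$ so small that $\bar\alpha\le1$ and $|v|\le1$ on $Z_2$ and its translates.

*Step 2: the effective velocity.* Let $g=\partial_tP+\operatorname{div}(Pv)$. By (1.3), applied to $C^1$ approximations of $P$, we have $|g|\le Ct_0|\operatorname{div}v|$. Set $z=\nu^{-1}k*P$ and $w=u-z$. Then
$$\nu\dot z=k*g+\int\big((v(x)-v(y))\cdot\nabla\big)k(x-y)\,P(y)\,dy.$$
By Step 1 the integral converges absolutely, and $\|\dot z\|_{\mathcal M(Z_2)}\le Ct_0$. Since $Lz=\nabla(P-\eta*P)$,
$$\mathcal Hw=-\rho\dot z-\nabla\eta*P,\qquad F=\nu\operatorname{div}w-\eta*P.$$
Lemmas 2.3(b) and 2.2 give
$$\|\nabla w\|_{C^{1/2}(Z_3)}+\|\partial_tw\|_{L^2(Z_3)}\le C\alpha.$$
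Thus $\operatorname{div}u$ and $\operatorname{div}v$ are bounded. So $\partial_t(\eta*P)=\eta*g-\nabla\eta*(Pv)$ is $O(t_0)$, and $\|F\|_{C^{1/2}(Z_3)}\le C\alpha$. Using (3.1), we also get $u\in H^1(Z_3)$ and
$$\|\nabla u\|_{L^\infty_tL^q_x(Z_3)}\le C_q\alpha\quad(q<\infty),\qquad\|\dot u\|_{L^2(Z_3)}\le C\alpha.$$

By continuity of $u$, the spatial bounds also hold at the top time of $Z_3$. Take $q=p$, scale back, and integrate the $p$-th power in $x_0$. With (3.6), this gives the bound on $\nabla u$ in (3.4). Estimate (3.5) follows from the bound on $\nabla w$, from (3.1), and from $d\log_+(1/d)\le d\log(1/r)+r$.

*Step 3: the acceleration.* Write $\rho\dot u^i=\partial_jS_{ij}$, where
$$S_{ij}=\mu\partial_ju^i+((\mu+\lambda)\operatorname{div}u-P)\delta_{ij}.$$
Let $\mathcal Df=\partial_tf+\operatorname{div}(vf)$. In $\mathcal D'(Z_3)$,
$$\mathcal D\partial_jS_{ij}=\partial_j\mathcal DS_{ij}-\partial_l(\partial_jv^l\,S_{ij}),\qquad\mathcal D\partial_ju=\partial_j\dot u+(\operatorname{div}v)\partial_ju-\partial_jv\cdot\nabla u.$$
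These identities follow by mollification, since $v$ is bounded and $\nabla v,\nabla u,S,\operatorname{div}S\in L^2$. Together with $\mathcal DP=g$, they yield
$$\mathcal H\dot u=\operatorname{div}G,\qquad|G|\le C|\nabla v|(1+|\nabla u|).$$
By Step 2, $\|G\|_{L^{2n+4}(Z_3)}\le C\bar\alpha$. Lemma 2.3(a) gives $\|\dot u\|_{C^{1/2}(Z_4)}\le C\bar\alpha$. Scaling back completes (3.4). ∎

## 4. The flow and the density

In this section the hypotheses of Proposition 3.1(b) hold, and $\rho(0)=\rho_0$. We decrease $\varepsilon_0$ if necessary. Note that $v$ also satisfies (3.3) and (3.5), and that $\nabla v\in L^1(0,T;L^p_{loc})$.

**Lemma 4.1.** *For every $y$ there is a unique trajectory $X(t,y)$ of $v$ with $X(0,y)=y$. The map $X$ is continuous, and $|X-y|\le Cc_T\sqrt t\le1$. With the notation $\bar f(t,y)=f(t,X(t,y))$,*
$$\int\rho f\,dx=\int\rho_0\bar f\,dy,\qquad\log\bar\rho(t)=\log\rho_0-\int_0^t\overline{\operatorname{div}v}\,ds.\tag{4.1}$$
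*In particular, $\|\bar f\|_\pm\simeq\|f\|_\pm$.*

*Proof.* Existence is Carathéodory's theorem. By (3.5), the distance $d(t)$ between two trajectories starting at $y$ satisfies
$$d\le C\sqrt t,\qquad d'\le\Big(\frac1{4t}+C\log\frac1r\Big)d+Cr.$$
Hence $t^{-1/4}d\le Cr^{1-Ct}$. Since $T\le\varepsilon_0^2$ is small, letting $r\to0$ gives $d=0$. The same argument gives uniqueness from positive starting times. Uniqueness and the Arzelà–Ascoli theorem give continuity.

On $[s,T]$ with $s>0$, $\operatorname{div}v$ is bounded, so [DL] applies. The trajectory through $(s,x)$ starts at a point $y_s(x)=x+O(\sqrt s)$. For $f\in C_c$, therefore,
$$\int\rho(t)f\,dx=\int\rho(s,x)f(X(t,y_s(x)))\,dx.$$
Letting $s\to0$ gives the first formula. It extends to measurable $f$, being an equality of measures.

The second formula holds between times $s$ and $t$. As $s\to0$, we have $\bar\rho(s)\to\rho_0$ in $L^1_{loc}$. Indeed, $\rho(s)\to\rho_0$ in $L^1_{loc}$, and $\rho_0\circ X(s)\to\rho_0$ by the first formula and approximation by continuous functions. ∎

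For a vector field $m$, write $k*m=\sum_ik^i*m^i$. Put $\psi^0=k*m_0$. Then
$$\psi^0=\Phi*(1-\Delta)\Psi_0=-\Psi_0+(\Phi+\eta)*\Psi_0.$$
The function $\|h(t)\|_{p,ul}$ is nonincreasing, and $\|h(2t)\|_\infty\le Ct^{-\sigma}\|h(t)\|_{p,ul}$. Thus $m_0\in B^{-1}_{\infty,\infty}$ and $\Psi_0\in B^0_{\infty,\infty}$. Since $\Phi+\eta\in W^{1,1}\subset B^0_{1,1}$,
$$\|\psi^0+\Psi_0\|_\infty\le C\|m_0\|_{\mathcal B_p},\tag{4.2}$$
with $C$ independent of $K$.

For $0<r\le1$ let $k_r=\eta_r*k$. These kernels satisfy
$$|\nabla^jk_r(x)|\le C\omega_j(x),\qquad\omega_j(x):=(r+|x|)^{1-n-j}\mathbf 1_{|x|\le2}\qquad(j=0,1,2).$$
Define $\psi_r=k_r*(\rho u)$, $\Theta_r=\eta_r*\eta*F$ and
$$\mathcal C_r(x)=\int\partial_jk_r^i(x-y)\,(v^j(x)-v^j(y))\,(\rho u^i)(y)\,dy.$$
Because $k_r$ is a gradient, $k_r*(Lu-\nabla P)=(\operatorname{div}k_r)*F$. The momentum equation therefore gives
$$\partial_t\psi_r=\eta_r*F-\Theta_r-\partial_jk_r^i*(\rho v^ju^i).\tag{4.3}$$
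The right side and its spatial derivatives lie in $L^1L^\infty$. Integrating along trajectories,
$$\int_0^t\overline{\eta_r*F}\,ds=\bar\psi_r(t)-\eta_r*\psi^0+\int_0^t(\bar\Theta_r-\bar{\mathcal C}_r)\,ds.\tag{4.4}$$

**Lemma 4.2.** *Uniformly in $r$, we have $\|\mathcal C_r(t)\|_\infty\le Cc(t)^2/t$. Moreover, with an error bounded in $L^\infty$,*
$$\nu\int_0^t\overline{\eta_r*\operatorname{div}u}\,ds=(\eta_r*\eta_{\sqrt t}*\psi^0)\circ X(t)-\eta_r*\psi^0-\int_0^t\bar{\mathcal C}_r\,ds+O(c_T).\tag{4.5}$$

*Proof.* Split the integral defining $\mathcal C_r$ at $|x-y|=\sqrt t$. By (3.3),
$$|\mathcal C_r|\le Ct^{1/4}\|v\|_{\dot C^{1/2}}\|u\|_\infty+Ct^{-\sigma}\|v\|_\infty\|u\|_{p,ul}\le Cc(t)^2/t.$$

Let $\tau=\sqrt t$. Since $\eta$ is even, $|k-k_\tau|\le C\tau^2|x|^{-n-1}$ for $|x|>2\tau$, and so $\|k-k_\tau\|_1\le C\tau$. Hence $\|k*(\rho u)(t)-\psi_\tau(t)\|_\infty\le Cc_T$. Next, (4.3) and $\|\nabla k_\tau\|_{p'}\le Ct^{-\sigma}$ give
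$$\|\psi_\tau(t)-\eta_\tau*\psi^0\|_\infty\le C\int_0^t\big(1+\tau^{-1}\|u\|_\infty+t^{-\sigma}\|v\|_\infty\|u\|_{p,ul}\big)ds\le Cc_T.$$
Add these two bounds and convolve with $\eta_r$. This gives $\psi_r(t)=\eta_r*\eta_{\sqrt t}*\psi^0+O(c_T)$. Insert it in (4.4), and use $|\Theta_r|+|\eta_r*P|\le C(1+\|u\|_\infty)$. ∎

If $\ell>0$ and $r=\ell$, the left side of (4.5) equals $\nu\log(\rho_0/\bar\rho(t))$. If $\ell=0$, it converges to that function in $L^1_{loc}$ as $r\to0$. This has two consequences.

First, if $\psi^0\in L^\infty$ and $\mathcal E(T)\le1$, then
$$\|\log\rho(t)\|_\infty\le\|\log\rho_0\|_\infty+2\nu^{-1}\|\psi^0\|_\infty+C_2\mathcal E(T).\tag{4.6}$$

Second, **the condition $\Psi_0\in L^\infty$ is necessary.** Any solution satisfies the hypotheses of this section, with $\ell=0$, on a short interval. Fix $t>0$ in that interval. The function $\eta_{\sqrt t}*\psi^0=k_{\sqrt t}*m_0$ is bounded, and so is $\log(\rho_0/\bar\rho(t))$. Letting $r\to0$ in (4.5) shows that $\psi^0\in L^\infty$. By (4.2), $\Psi_0\in L^\infty$.

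## 5. Existence and stability

Assume (1.2). By (4.2), we can choose $K$, depending on $A$, with
$$\log K\ge\|\log\rho_0\|_\infty+2\nu^{-1}\|\psi^0\|_\infty+1.$$
Let $\varepsilon_0,C_1,C_2$ correspond to this $K$, and put $\beta(t)=C_1c(t)/\sqrt t$. Choose $\varepsilon_A$ so that $\mathcal E(T)\le\varepsilon_A$ implies
$$\mathcal E(T)\le\varepsilon_0,\qquad\|\beta\|_{L^2(0,T)}\le\varepsilon_0,\qquad C_2\mathcal E(T)\le\tfrac12.$$

**Approximate solutions.** Fix $\ell\in(0,1]$. The set $\mathcal V=\{U:|U(t,x)|\le\beta(t)\}$ is closed and convex in $L^2L^2_-$. For $U\in\mathcal V$, let $v=\eta_\ell*U$, and let $\rho$ solve the continuity equation with datum $\rho_0$. Then $(\rho,v)$ is admissible with a constant $K_\ell$ independent of $U$. By Lemma 2.1(a), (3.2) has a unique solution $u\in L^2L^2_-$, bounded independently of $U$. Define
$$\mathcal TU=u\min(1,\beta/|u|)\in\mathcal V.$$

Apply Lemma 2.3(a) on cylinders so short that the $L^2$ norm of $\beta$ on them is below $\delta(K_\ell)$. It shows that the fields $u$ are uniformly bounded and equicontinuous on compact subsets of $(0,T]\times\mathbb R^n$. By dominated convergence, $\mathcal T\mathcal V$ is precompact.

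If $U_j\to U$, then $v_j\to v$ in $L^2C^1_{loc}$, and so $\rho_j\to\rho$ in $L^1_{loc}$. Every limit point of $u_j$ satisfies (3.2) and therefore equals $u$. Thus $\mathcal T$ is continuous, and Schauder's theorem gives a fixed point $U$.

For this fixed point, $t\mapsto\|\log\rho(t)\|_\infty$ is continuous, because $\operatorname{div}v\in L^1L^\infty$. Suppose it is at most $\log K$ on $[0,T']$. Then (3.3) gives $|u|\le\beta$ there, so $U=u$. Now (4.6) applies and improves the bound to $\log K-\frac12$. It follows that $K^{-1}\le\rho\le K$ and $v=\eta_\ell*u$ on all of $[0,T]$. Call this solution $(\rho_\ell,u_\ell,v_\ell)$.

**The limit $\ell\to0$.** By Proposition 3.1, along a subsequence, $u_\ell,v_\ell\to u$ and $F_\ell\to F$ locally uniformly for $t>0$, and $\rho_\ell\rightharpoonup\rho$ weak-$*$. Also $|u_\ell|^2$ and $\nabla u_\ell$ have $\|\cdot\|_{p,ul}$ norms at most $Ct^{\sigma-1}$. They are therefore bounded in $L^q_{loc}([0,T]\times\mathbb R^n)$ for some $q>1$. Every term passes to the limit, except possibly the pressure.

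To treat the pressure, define
$$D=\operatorname*{w-lim}\rho_\ell\log\rho_\ell-\rho\log\rho\ \ge\ \frac1{2K}\operatorname*{w-lim}|\rho_\ell-\rho|^2.$$
By (1.3), applied to $\rho_\ell$ and to $\rho$,
$$\partial_tD+\operatorname{div}(Du)=-\operatorname*{w-lim}(\rho_\ell-\rho)\operatorname{div}v_\ell,\qquad D|_{t=0}=0.$$
Write
$$\nu\operatorname{div}v_\ell=\eta_\ell*(F_\ell+P(\rho))+\eta_\ell*(P(\rho_\ell)-P(\rho)).$$
The first term converges strongly for $t>0$ and contributes nothing. The product of the second with $\rho_\ell-\rho$ is bounded by $C(|\rho_\ell-\rho|^2+\eta_\ell*|\rho_\ell-\rho|^2)$. Hence
$$\partial_tD+\operatorname{div}(Du)\le CD.$$
Testing with $e^{-\langle x\rangle}$ and applying Gronwall's lemma gives $D=0$. So $\rho_\ell\to\rho$ strongly, and $(\rho,u)$ solves (1.1). Proposition 3.1 with $\ell=0$ gives the stated bounds. This proves part 1 of Theorem 1.

For part 3, note that $\mathcal E^j(T)\le\mathcal E(T)+\|m_0^j-m_0\|_{\mathcal B_p}$. The solutions therefore exist on a common interval with common bounds. The argument just given, without mollification, shows that every subsequence has a further subsequence converging to a solution with data $(\rho_0,m_0)$. Uniqueness, proved next, identifies the limit.

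## 6. Uniqueness

Let $(\rho_i,u_i)$, $i=1,2$, be solutions with the same data. Shrink $T$ so that Sections 3 and 4 apply to both, with $\ell=0$. Let $X_i$ be their flows. A bar on a quantity with index $i$ means composition with $X_i$. Put
$$\xi=\|X_1-X_2\|_-,\qquad V=\|\bar u_1-\bar u_2\|_-,\qquad R=\|\bar\rho_1-\bar\rho_2\|_-.$$
Then $\xi(t)\le\int_0^tV$, and $V\le Ct^{\sigma-1/2}$ by (3.3). In particular, $t^{-\gamma}V\in L^2(0,T)$. Fix $0<r<1/3$ and let $\Lambda=\log(1/r)$. By (3.5),
$$\|u_2(X_1)-u_2(X_2)\|_-\le C(c_T/t+\Lambda)\xi+Cr.\tag{6.1}$$

**Step 1: the velocities.** Let $T'\le T$ and $\phi\in C_c^\infty([0,T')\times\mathbb R^n)$. Put $D_i=\partial_t+u_i\cdot\nabla$. Subtracting the weak formulations gives
$$\iint(u_1-u_2)\cdot\mathcal H_1^*\phi=\iint(P(\rho_1)-P(\rho_2))\operatorname{div}\phi+\iint u_2\cdot(\rho_1D_1\phi-\rho_2D_2\phi).\tag{6.2}$$
Use (4.1) and integrate by parts in time. The last term becomes
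$$\iint\rho_0\big(u_2(X_1)-u_2(X_2)\big)\cdot(D_1\phi)(X_1)-\iint\rho_0\,\dot u_2(X_2)\cdot\big(\phi(X_1)-\phi(X_2)\big).$$
Here $\partial_t\bar u_2=\dot u_2(X_2)$, by mollification of $u_2\in H^1_{loc}$ and (4.1). The boundary term at time $s$ is $O(s^{-1/2}\xi(s))=O(s^\sigma)$, so it vanishes as $s\to0$.

For $|x-x'|\le2$ we have the standard inequality
$$|f(x)-f(x')|\le C|x-x'|\big(M|\nabla f|(x)+M|\nabla f|(x')\big),$$
where $M$ is the maximal operator over radii at most $4$. Since $M$ is bounded on $L^2_+$,
$$\int|f(X_1)-f(X_2)|\,dy\le C\xi\|\nabla f\|_+.\tag{6.3}$$
By (3.4), the term containing $\dot u_2$ is thus at most $Cc_Tt^{-3/2}\xi\|\nabla\phi\|_+$ at time $t$.

With $\Pi(\rho)=P(\rho)/\rho$, the pressure term at time $t$ equals
$$\int\rho_0\big[\Pi(\bar\rho_1)(\operatorname{div}\phi)(X_1)-\Pi(\bar\rho_2)(\operatorname{div}\phi)(X_2)\big]dy.$$
By (6.3), its absolute value is at most $C(R\|\nabla\phi\|_++\xi\|\nabla^2\phi\|_+)$.

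Using also (6.1), the right side of (6.2) is bounded by
$$C\int_0^{T'}Y\big(\|\partial_t\phi\|_++\|\nabla^2\phi\|_++t^{-1/2}\|\nabla\phi\|_+\big)dt,\qquad Y:=(c_T/t+\Lambda)\xi+\sqrt t\,R+r.$$
By density, the resulting inequality holds for all $\phi\in\mathcal W_+$. Lemma 2.1(c) and duality then bound $t^{-\gamma}(u_1-u_2)$ in $L^2L^2_-$. With (6.1), we conclude that
$$\int_0^{T'}t^{-2\gamma}V^2\,dt\le C\int_0^{T'}t^{-2\gamma}Y^2\,dt\qquad\text{for all }T'\le T.\tag{6.4}$$

**Step 2: the densities.** By (4.1),
$$\nu\log\bar\rho_i(t)=\nu\log\rho_0-\int_0^t\big(P(\bar\rho_i)+\bar F_i\big)ds.$$
We may replace $F_i$ by $\eta_r*F_i$ at a small cost. Indeed, by (3.4), splitting at $t=r$,
$$\int_0^T\|F_i-\eta_r*F_i\|_-\,dt\le C\int_0^T\min(t^{\sigma-1},r^{1/2}t^{-5/4})\,dt\le Cr^\gamma.$$
We then use (4.4), in which the term $\eta_r*\psi^0$ is the same for both solutions. It remains to compare $\bar\psi_r$, $\bar{\mathcal C}_r$ and $\bar\Theta_r$.

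For two labels $y,y'$ put
$$d_i=X_i(y)-X_i(y'),\qquad b_i=\bar u_i(y)-\bar u_i(y'),\qquad u_i'=\bar u_i(y'),\qquad\rho_i'=\bar\rho_i(y').$$
Let $\zeta=\eta_r*\eta$, which is bounded in $C^2$ uniformly in $r$. By (4.1), the three quantities are the integrals against $\rho_0(y')\,dy'$ of
$$k_r(d_i)\cdot u_i',\qquad((b_i\cdot\nabla)k_r)(d_i)\cdot u_i',\qquad\frac{\nu\nabla\zeta(d_i)\cdot u_i'-\zeta(d_i)P(\rho_i')}{\rho_i'}.$$

Suppose $|d_1|\le|d_2|$; the other case is symmetric. Since $n\ge2$, we can join $d_1$ to $d_2$ by a path of length at most $C|d_1-d_2|$ that avoids $B(0,|d_1|)$. Hence
$$|\nabla^jk_r(d_1)-\nabla^jk_r(d_2)|\le C\omega_{j+1}(d_1)|d_1-d_2|\qquad(j=0,1).$$
Also $|b_1|\le C(1/t+\Lambda)(r+|d_1|)$ by (3.5), and $|b_i|+|u_i'|\le Ct^{-1/2}$. Set $\Omega_j=\omega_j(d_1)+\omega_j(d_2)$. The differences of the three integrands are bounded, respectively, by constant multiples of
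$$\begin{gathered}\Omega_0|u_1'-u_2'|+\Omega_1t^{-1/2}|d_1-d_2|,\\ \Omega_1t^{-1/2}\big((1/t+\Lambda)|d_1-d_2|+|b_1-b_2|+|u_1'-u_2'|\big),\\ \Omega_0\big(|u_1'-u_2'|+t^{-1/2}|d_1-d_2|+t^{-1/2}|\rho_1'-\rho_2'|\big).\end{gathered}$$

The kernels $\Omega_j(y,y')$ are symmetric and supported in $|y-y'|\le4$. By (4.1), $\int\Omega_0\,dy'\le C$ and $\int\Omega_1\,dy'\le C\Lambda$. Put $W=V+(1/t+\Lambda)\xi$. Schur's test shows that the differences of $\bar\psi_r$, $\bar{\mathcal C}_r$ and $\bar\Theta_r$ have $L^2_-$ norms at most
$$C(V+\Lambda t^{-1/2}\xi),\qquad C\Lambda t^{-1/2}W,\qquad C\big(V+t^{-1/2}(\xi+R)\big).$$
Since $t^{-1/2}\xi(t)\le\int_0^ts^{-1/2}V\,ds$, we obtain
$$R(t)\le Cr^\gamma+CV(t)+C\int_0^ts^{-1/2}(\Lambda W+R)\,ds.$$
Define $Jf(t)=\sqrt t\int_0^ts^{-1/2}f(s)\,ds$. Gronwall's lemma gives
$$\sqrt t\,R\le C\big(r^\gamma+\sqrt t\,V+\Lambda JW\big).\tag{6.5}$$

**Step 3: conclusion.** Let $\kappa=N\Lambda$, with $N\ge1$ to be chosen. Put $\|f\|_*=\|t^{-\gamma}e^{-\kappa t}f\|_{L^2(0,T)}$. Considering $s<t/2$ and $t/2\le s<t$ separately, we find
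$$(1/t+\kappa)(t/s)^{1/2-\gamma}e^{-\kappa(t-s)}\le2t^{-1}(t/s)^{1/2-\gamma}+2\kappa e^{-\kappa(t-s)}.$$
Hardy's inequality, which applies because $\gamma>0$, and Young's inequality give
$$\|(1/t+\kappa)Jf\|_*\le C\|f\|_*,\tag{6.6}$$
with $C$ independent of $\kappa$. Since $\xi\le JV$, it follows that $\|W\|_*\le C\|V\|_*$.

Inequality (6.4) holds for every $T'$, so it remains true with the decreasing weight $e^{-2\kappa t}$ inserted. Combining it with (6.5), (6.6) and $\sqrt T\le c_T$,
$$\|V\|_*\le C\|Y\|_*\le C(c_T+1/N)\|V\|_*+Cr^\gamma.$$
The constant is independent of $T$, $N$ and $r$. Choose $T$ small and $N$ large, and absorb the first term. Then
$$\|V\|_{L^2(0,t)}\le e^{\kappa t}\|V\|_*\le Cr^{\gamma-Nt}.$$
Letting $r\to0$ gives $V=0$ for $t<\min(T,\gamma/N)$. There $X_1=X_2$, and (4.1) gives $\rho_1=\rho_2$ and $u_1=u_2$.

Finally, suppose the solutions agree up to a time $t_*>0$ inside their original interval of existence. Lemma 2.3(a), applied on small cylinders, shows that both velocities are bounded near $t_*$. By weak continuity, the solutions have the same density and momentum at $t_*$, and this momentum lies in $L^\infty\subset\mathcal B_p$. The argument therefore restarts at $t_*$. This completes the proof of Theorem 1. ∎

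## 7. Proof of Theorem 2

We use a vortex whose centrifugal effect on the density accumulates over many scales.

**The data.** Let $x^\perp=(-x_2,x_1,0,\dots,0)$, define $\nabla^\perp$ likewise, and let $\Gamma_s$ be the heat kernel. For $0<a<b$ put
$$U_{a,b}=\frac{x^\perp}{|x|^2}\big(e^{-|x|^2/4b}-e^{-|x|^2/4a}\big)=-\tfrac12(4\pi)^{n/2}\int_a^b\tau^{n/2-1}\nabla^\perp\Gamma_\tau\,d\tau.$$
For small $\varepsilon>0$ take
$$\rho_0=1,\qquad u_0=\varepsilon U_{a,b},\qquad b=\varepsilon^2,\qquad\log(b/a)=\varepsilon^{-2}\log(1/\varepsilon).$$
The Littlewood–Paley blocks satisfy
$$2^{j(n/q-1)}\|\dot\Delta_jU_{a,b}\|_q\le C\int_a^b(2^j\sqrt\tau)^ne^{-4^j\tau/C}\,\frac{d\tau}\tau.$$
The right side is bounded in $j$, and its sum over $j$ is at most $C\log(b/a)$. So for $s>2$,
$$\|u_0\|_{\dot B^{n/q-1}_{q,s}}\le C\varepsilon(\log(b/a))^{1/s}\to0.$$
The explicit formula also gives $\|u_0\|_n\le C\varepsilon(\log(b/a))^{1/n}$, which tends to $0$ if $n\ge3$.

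Fix $p\in(n,\infty)$. The integral formula gives $\|e^{t\Delta}U_{a,b}\|_p\le Ct^{\sigma-1/2}$. Hence $c_b\le C\varepsilon$.

**A bound implied by bounded density.** Let $T^*$ be the maximal existence time. Suppose that, for some $K$ and a sequence $\varepsilon\to0$, we have $K^{-1}\le\rho\le K$ on $[0,\min(T^*,b))$. The theorem follows once we reach a contradiction.

By (3.3), $[u]_T\le\varepsilon_0$ implies $[u]_T\le C\varepsilon$. Since $[u]_T$ is continuous in $T$ and vanishes as $T\to0$, Proposition 3.1 applies on the whole interval when $\varepsilon$ is small. In particular, $u$ is bounded near its right endpoint. Restarting with Theorem 1 shows that $T^*>b$.

As $r\to0$, $\mathcal C_r$ converges pointwise to the absolutely convergent integral $\mathcal C_0$ with kernel $\nabla k$, and $\mathcal C_0$ is continuous in $x$. Here $\psi^0=0$, so (4.5) gives
$$\Big|\int_0^t\mathcal C_0(s,X(s,y))\,ds\Big|\le C\qquad(t\le b).\tag{7.1}$$
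This holds for almost every $y$, and by continuity for $y=0$. The constant is independent of $\varepsilon$.

**The commutator at intermediate times.** We claim that there is $c_*>0$ such that, as $\varepsilon\to0$,
$$\tau\varepsilon^{-2}\,\mathcal C_0(\tau,X(\tau,0))\to-c_*\quad\text{uniformly for }a/\varepsilon\le\tau\le\varepsilon b.\tag{7.2}$$
Take any such times $\tau=\tau(\varepsilon)$, and set
$$\tilde u=\varepsilon^{-1}\sqrt\tau\,u(\tau t,\sqrt\tau x),\qquad\tilde\rho=\rho(\tau t,\sqrt\tau x).$$
These functions solve
$$\partial_t\tilde\rho+\varepsilon\operatorname{div}(\tilde\rho\tilde u)=0,\qquad\partial_t(\tilde\rho\tilde u)+\varepsilon\operatorname{div}(\tilde\rho\tilde u\otimes\tilde u)-L\tilde u+\tfrac\tau\varepsilon\nabla P(\tilde\rho)=0,$$
with data $(1,U_{a/\tau,b/\tau})$. By Proposition 3.1, the fields $\tilde u$ are uniformly bounded and Hölder continuous for $t\le1$ bounded away from $0$. Moreover,
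$$\|\tilde u(t)\|_{L^p(B(0,2/\sqrt\tau))}\le Ct^{\sigma-1/2}.$$

The first equation shows that $\tilde\rho(t)\rightharpoonup1$ for every $t\le1$. So every limit point of $\tilde u$ lies in $L^2L^2_-$ and solves $\partial_tw=Lw$ with datum $x^\perp/|x|^2$. By Lemma 2.1(a), this limit is unique. Hence $\tilde u(1)$ converges locally uniformly to
$$w_*=e^{\mu\Delta}\big(x^\perp/|x|^2\big)=g(|x|)\,x^\perp,\qquad g>0.$$

Also $X(\tau,0)/\sqrt\tau=O(\varepsilon)$. We may therefore pass to the limit in the rescaled integral defining $\mathcal C_0$. The Hölder bound controls the singularity uniformly, and the $L^p$ bound controls the tail. Since $w_*(0)=0$ and $y\cdot w_*(y)=0$, the limit is
$$-\int\frac{|w_*|^2-n(y\cdot w_*)^2/|y|^2}{|S^{n-1}||y|^n}\,dy=-\int\frac{|w_*|^2}{|S^{n-1}||y|^n}\,dy=:-c_*<0.$$
This proves (7.2).

Consequently, for small $\varepsilon$,
$$\int_{a/\varepsilon}^{\varepsilon b}\mathcal C_0(s,X(s,0))\,ds\le-\frac{c_*}2\,\varepsilon^2\log\frac{\varepsilon^2b}a\longrightarrow-\infty.$$
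This contradicts (7.1). ∎
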